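\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\W}{\mathcal W}
\newcommand{\bc}{\mathbf c}
\newcommand{\bfm}{\mathbf m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
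\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Triple products beyond the crown]
{The exponential decay of triple products in higher rank: beyond the complex crown}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponential rate of decay of triple products of joint eigenfunctions on the compact locally symmetric spaces of a complex simple Lie group of any rank. The rate is in general not convex, and the rate obtained from the complex crown is its convex envelope. For real simple groups we show that the rate does not depend on the lattice, and that the crown bound can be improved exponentially in almost every direction unless the root system has type $C$ or $BC$.
\end{abstract}
\maketitle

\section{Introduction}

Let $X=G/K$ be an irreducible Riemannian symmetric space of the non-compact type with base point $o$. Every eigenfunction of the Laplacian on $X$ continues holomorphically to the {\it complex crown}
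$$\Xi=G\exp(i\Omega)o\subseteq G_\C/K_\C,\qquad
\Omega=\{Y\in\fa:\ |\alpha(Y)|<\tfrac\pi2\ \text{ for all roots }\alpha\}$$
(cf.\ \cite{AG,KS,KSch}). The size of the continuation is governed by convex geometry. Kr\"otz and Otto \cite{KOt} proved a convexity theorem for the complexified polar decomposition of $SL(2,\R)$ and deduced that positive definite spherical functions are bounded on $\Xi$. General groups are treated in \cite{Kr}, and the behavior at the boundary of $\Xi$ in \cite{KOp}.

A main reason for studying this growth is the problem of {\it triple products}. For a discrete subgroup $\Gamma$ and joint eigenfunctions $f_1,f_2,f_3$ on $\Gamma\backslash X$ set
$$\bc(f_1,f_2,f_3)=\int_{\Gamma\backslash G}f_1(go)f_2(go)f_3(go)\,dg\ .$$
How fast does this number decay when the spectral parameter $\lambda$ of $f_3$ tends to infinity? Sarnak \cite{Sa} and Petridis \cite{Pe} found the exponential rate for hyperbolic manifolds. Bernstein and Reznikov \cite{BR} explained it by the analytic continuation of representations of $SL(2,\R)$, and Kr\"otz and Stanton \cite{KS} developed analysis on $\Xi$ in order to carry this method to other groups. In any rank the method gives, for fixed $f_1,f_2$ on a compact quotient,
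\begin{equation}\label{crown}
|\bc(f_1,f_2,f_3)|\le C_\epsilon\, e^{-(1-\epsilon)\kappa_\Omega(\re\lambda)}\|f_3\|_2,
\qquad \kappa_\Omega(\lambda)=\sup_{Y\in\Omega}\la\lambda,Y\ra\ .
\end{equation}
As $\Xi$ is the largest invariant domain to which all eigenfunctions extend, one might expect $\kappa_\Omega$ to be the true exponent. In rank one it is, and we know of no better general exponent in the literature.

\medskip The purpose of this paper is to show that in higher rank the true exponent is a different one. Let $\fg=\fk+\fp$ be the Cartan decomposition and $\theta$ the Cartan involution. For $\xi\in\fp$ define
\begin{equation}\label{kappa}
\kappa(\xi)=\frac\pi2\min\Big\{\sum_{n\ge1}n|E_n|^2:\ E_n\in\fg,\ \ \sum_{n\ge1}[\theta E_n,E_n]=\xi\Big\},
\end{equation}
the sums being finite. For $\Lambda=(\lambda_1,\lambda_2,\lambda_3)\in\fa^3$ put
$$I(\Lambda)=\min\{\kappa(\xi_1+\xi_2+\xi_3):\ \xi_i\in\Ad(K)\lambda_i\}\ .$$
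Thus $I$ vanishes exactly when the $\lambda_i$ satisfy the generalized triangle inequalities, and $I(0,0,\lambda)=\kappa(\lambda)$. Our main result consists of the next two theorems.

\medskip\noindent{\bf Theorem \ref{upper}.} {\it Let $G$ be a complex simple group. There are $C,M>0$, depending only on $G$, with the following property. If $\Gamma$ is discrete and $f_i\in L^{p_i}(\Gamma\backslash X)$, $\sum 1/p_i=1$, are joint eigenfunctions with parameters $\Lambda=(\lambda_1,\lambda_2,\lambda_3)$, then
$$|\bc(f_1,f_2,f_3)|\le C(1+|\Lambda|)^M e^{-I(\re\Lambda)}\prod_i\|f_i\|_{p_i}\ .$$}

\noindent{\bf Theorem \ref{sharp}.} {\it Let $G$ be a complex simple group and $\Gamma$ a torsion-free cocompact lattice. For every $\Lambda\in\fa^3$ there are, as $\tau\to\infty$, $L^2$-normalized joint eigenfunctions on $\Gamma\backslash X$ with parameters $\tau\Lambda+o(\tau)$ such that
$$|\bc(f_1,f_2,f_3)|=e^{-\tau I(\Lambda)+o(\tau)}\ .$$}

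For fixed $f_1,f_2$ this replaces $\kappa_\Omega$ in (\ref{crown}) by $\kappa$. We will see that $\kappa_\Omega$ is the convex envelope of $\kappa$. The difference can be large. For $SL(r+1,\C)$ and $\lambda=(a_1,\dots,a_r,-\sum a_j)$ with $a_1\ge\dots\ge a_r\ge0$ one has
$$\kappa_\Omega(\lambda)=\frac\pi2\sum_j a_j,\qquad
\kappa(\lambda)=\frac\pi2\sum_j\big(1+\lfloor\log_2j\rfloor\big)a_j\ .$$
The two exponents agree only on a set $\mathcal S$ which is contained in finitely many hyperplanes, unless the root system is of type $C_r$ or $BC_r$. In type $A_r$ the set $\mathcal S$ consists of the self-dual parameters.

Much of the argument applies to all real simple groups. In Section 4 we compare triple products, from above and from below, with the integral over $X$ of a product of three spherical functions. It follows that the exponent is the same for all torsion-free cocompact lattices. For complex groups this integral is an average of the density of a stochastic area, which leads to (\ref{kappa}). For real groups we have no closed formula, but the crown bound can be beaten in the same directions:

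\medskip\noindent{\bf Theorem \ref{real}.} {\it Let $G$ be a real simple group, $\Gamma$ a discrete subgroup, and $f_1\in L^\infty$, $f_2\in L^2$ joint eigenfunctions on $\Gamma\backslash X$. Let $\mathcal C\subseteq\fa$ be a closed cone with $\mathcal C\cap\mathcal S=\{0\}$. Then there are $C,\epsilon>0$ such that
$$|\bc(f_1,f_2,f)|\le Ce^{-\kappa_\Omega(\re\lambda)-\epsilon|\lambda|}\|f\|_2$$
for all joint eigenfunctions $f\in L^2$ whose parameter satisfies $\re\lambda\in\mathcal C$.}

\medskip Two things are not proved here. That Theorems \ref{upper} and \ref{sharp} hold verbatim for real groups remains a conjecture. Also, for $\Lambda=(0,0,\lambda)$ the first two eigenfunctions in Theorem \ref{sharp} have parameters $o(\tau)$, and we obtain no lower bound for a fixed pair.

\section{Notation and general facts}

Throughout, $G$ is a connected non-compact simple Lie group contained in its simply connected complexification $G_\C$. Complex groups are regarded as real groups. We fix a positive multiple $\la\cdot,\cdot\ra$ of the Killing form of $\fg$, extend it bilinearly to $\fg_\C$, and set $|E|^2=-\la E,\theta E\ra$ for $E\in\fg$. Let $\fa\subseteq\fp$ be maximal abelian, $r=\dim\fa$ and $d=\dim\fp$. We identify $\fa^*$ with $\fa$. The restricted root system is $\Sigma$, its Weyl group is $\W$, and $\rho$ is the half sum of the positive roots with multiplicities. Measures satisfy $dg=dx\,dk$ with $dk$ of mass one. The constants $C,M$ may change from line to line.

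Write $g\in Na(g)K$ for the Iwasawa decomposition. The spherical function with parameter $\lambda\in\fa_\C$ is
$$\phi_\lambda(go)=\int_Ka(kg)^{\rho+i\lambda}\,dk\ .$$
A {\it joint eigenfunction with parameter $\lambda$} is a non-zero smooth function on $X$ with $\int_Kf(gkho)\,dk=\phi_\lambda(ho)f(go)$ for all $g,h\in G$. The parameter is defined up to $\W$, and the Laplace eigenvalue is $-\la\lambda,\lambda\ra-|\rho|^2$. If $f\in L^p(\Gamma\backslash X)$, then $\phi_\lambda$ is bounded, so that $|\im\lambda|\le|\rho|$ by the Helgason--Johnson theorem. If $p=2$, then $\phi_\lambda$ is positive definite. For real $\lambda$ one has $|\phi_\lambda|\le\phi_0\in L^3(X)$.

On a compact quotient an orthonormal basis of joint eigenfunctions has $O(T^d)$ members with $|\lambda|\le T$, and these are bounded by $CT^M$ $(T\ge1)$.

Let $PW_R$ be the space of entire functions on $\fa_\C$ which are $O((1+|\lambda|)^{-n}e^{R|\im\lambda|})$ for every $n$. By the spherical Paley--Wiener theorem, each $h\in PW_R^\W$ determines a smooth $G$-invariant kernel $\mathsf k$ on $X\times X$, supported within distance $R$ of the diagonal, such that
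\begin{equation}\label{kernel}
\int_X\mathsf k(y,x)f(y)\,dy=h(\lambda)f(x)
\end{equation}
for all joint eigenfunctions with parameter $\lambda$. The Plancherel theorem gives
\begin{equation}\label{planch}
\int_X\mathsf k(y,x)\overline{\mathsf k(y,o)}\,dy=\int_\fa|h(\lambda)|^2\phi_\lambda(x)\,d\sigma(\lambda),
\end{equation}
where $\sigma$ is $\W$-invariant with density $O((1+|\lambda|)^{d-r})$. For the facts on spherical functions see \cite[Ch.\ IV]{He}. We fix a function $\chi\in PW_1$ with $\chi(0)=1$ and $\chi\ge0$ on $\fa$, and orthonormal coordinates $\xi_1,\dots,\xi_r$ on $\fa$. For $\sinc z=z^{-1}\sin z$ we have
\begin{equation}\label{sinc}
|\sinc z|\le e^{|\im z|}\min(1,|\re z|^{-1})\ .
\end{equation}

Finally we recall the structure of $\Xi$ at a boundary point (cf.\ \cite{GK}, \cite[\S2]{KOp}). Let $Y_0$ be an extreme point of $\overline\Omega$ and $z_0=\exp(iY_0)o$. For $j=0,\pm1$ let $\fg_j$ be the eigenspace of $\ad Y_0$ for the eigenvalue $j\pi/2$. Put $\Sigma_1=\{\alpha\in\Sigma:\alpha(Y_0)=\pi/2\}$ and
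$$\fh=(\fg_0\cap\fk)+\big((\fg_1+\fg_{-1})\cap\fp\big),\qquad
\fq=(\fg_0\cap\fp)+\big((\fg_1+\fg_{-1})\cap\fk\big)\ .$$
Then $\fh=\fg\cap e^{i\ad Y_0}\fk_\C$ and $\fq=\fg\cap e^{i\ad Y_0}\fp_\C$. The analytic subgroup $H$ with Lie algebra $\fh$ fixes $z_0$. Up to compact ideals, $(\fh+\fq,\fh)$ is a non-compactly causal symmetric pair. We need two standard properties of such pairs (cf.\ \cite{HO}).

\begin{lemma}\label{causal}
\begin{enumerate}
\item The set $\mathcal V=\Ad(H)\{Y\in\fa:\alpha(Y)>0\text{ for all }\alpha\in\Sigma_1\}$ is an open convex cone in $\fq$ whose closure contains no line.
\item Every element of $\fg_1$ is conjugate under $H\cap K$ to a sum of root vectors for mutually orthogonal roots in $\Sigma_1$.
\end{enumerate}
\end{lemma}

The sum of two roots in $\Sigma_1$ is never a root. Hence orthogonal roots in $\Sigma_1$ are strongly orthogonal.

\section{The structure of the exponent}

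In this section $G$ may be real or complex. Write $\Psi(E)=[\theta E,E]\in\fp$. Then
\begin{equation}\label{moment}
\la\Psi(E),Z\ra=-\la[Z,E],\theta E\ra\qquad(Z\in\fp)
\end{equation}
is the quadratic form of the symmetric operator $\ad Z$ on the Euclidean space $\fg$. In particular $\Psi(E)=|E|^2\alpha$ for $E\in\fg^\alpha$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item The minimum in (\ref{kappa}) exists and is attained with $E_n=0$ for $n>d$.
\item The function $\kappa$ is $K$-invariant, positively homogeneous of degree one, and Lipschitz. We denote its Lipschitz constant by $L$.
\item If $(E_n)$ is a minimizer for $\xi$, then there is a $Y\in\fp$ with $[Y,E_n]=nE_n$ for all $n$. One has $[Y,\xi]=0$ and $\kappa(\xi)=\frac\pi2\la\xi,Y\ra$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Conjugate $\xi$ into $\fa$ and expand it in simple roots and their negatives. This gives a representation with $\sum n|E_n|^2\le C|\xi|$. If a representation has more than $d$ non-zero $E_n$, there is a non-trivial relation $\sum s_n\Psi(E_n)=0$ among them. Replace $E_n$ by $\sqrt{1+ts_n}\,E_n$. The cost is affine in $t$, and we can move $t$ without raising the cost until one term vanishes. So $d$ terms suffice, and renumbering them $1,\dots,d$ does not raise the cost. The minimum now exists by compactness.

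(2) Only the last claim needs proof. Put a minimizer for $\xi$ in the places $1,\dots,d$ and one for $\eta$ in the places $d+1,\dots,2d$. Then
$$\kappa(\xi+\eta)\le\kappa(\xi)+(d+1)\kappa(\eta)\le\kappa(\xi)+C|\eta|\ .$$

(3) By (2), $(E_n)$ minimizes $\frac\pi2\sum n|E_n|^2+L|\sum\Psi(E_n)-\xi|$ without constraint. So the differential of $\sum n|E_n|^2$ vanishes on the kernel of the differential of $\sum\Psi(E_n)$. It therefore equals the differential of $\la\sum\Psi(E_n),Y\ra$ for some $Y\in\fp$. By (\ref{moment}) this says that $[Y,E_n]=nE_n$. The remaining assertions follow.
\end{proof}

\begin{definition}
Let $\mathcal S$ be the set of all $\sum t_j\gamma_j$, where $t_j\ge0$ and the $\gamma_j$ are mutually orthogonal roots with $\gamma_j(Y_0)=\pi/2$ for a common extreme point $Y_0$ of $\overline\Omega$.
\end{definition}

\begin{prop}\label{envelope}
\begin{enumerate}
\item The function $\kappa_\Omega$ is the largest convex minorant of $\kappa|_\fa$.
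\item One has $\kappa(\lambda)=\kappa_\Omega(\lambda)$ if and only if $\lambda\in\mathcal S$.
\item If $\Sigma$ has type $C_r$ or $BC_r$, $r\ge1$, then $\mathcal S=\fa$. Otherwise $\mathcal S$ is contained in a finite union of hyperplanes.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $Y\in\overline\Omega$, formula (\ref{moment}) gives $\la\Psi(E),Y\ra\le\frac\pi2|E|^2$. Hence $\kappa_\Omega\le\kappa$. Since $\overline\Omega$ is the polar of $\frac2\pi\Sigma$, we have
$$\kappa_\Omega(\lambda)=\tfrac\pi2\min\Big\{\sum t_\alpha:\ t_\alpha\ge0,\ \sum t_\alpha\alpha=\lambda\Big\}.$$
As $\kappa(t\alpha)\le\frac\pi2t$ for $t\ge0$, every convex minorant is at most $\kappa_\Omega$.

(2) Choose an extreme point $Y_0$ with $\kappa_\Omega(\lambda)=\la\lambda,Y_0\ra$. Equality forces $E_1\in\fg_1$ and $E_n=0$ for $n\ge2$ in a minimizer. Then $\lambda\in\mathcal S$ by Lemma \ref{causal}(2). Conversely, $\sum t_j\gamma_j=\Psi(E)$ for a sum $E\in\fg_1$ of root vectors with $|E|^2=\sum t_j$, and this gives equality.

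(3) In types $C_r$ and $BC_r$ use the $r$ longest positive roots with arbitrary signs. Conversely, suppose that $\Sigma_1$ contains an orthogonal basis $\gamma_1,\dots,\gamma_r$. Then $\W$ contains all sign changes of this basis. So every root $\sum c_j\gamma_j$ satisfies $c_j\in\frac12\mathbb Z$ and $\sum|c_j|\le1$. An irreducible root system with this property has type $C_r$ or $BC_r$.
\end{proof}

\begin{example}\label{SLn}
Let $G=SL(r+1,\R)$ or $SL(r+1,\C)$ and $\la E,F\ra=\re\operatorname{tr}EF$, so that $\Psi(E)=[E,E^*]$. Number the coordinates $0,\dots,r$, and let $\lambda=\operatorname{diag}(-\sum a_j,a_1,\dots,a_r)$ with $a_1\ge\dots\ge a_r\ge0$. Put $l(0)=0$ and $l(j)=1+\lfloor\log_2j\rfloor$. We claim that
$$\kappa(\lambda)=\frac\pi2\sum_{j=1}^rl(j)a_j\ .$$

Consider the tree in which $j\ge1$ has the parent $p(j)=j-2^{l(j)-1}$. Let $t_j$ be the sum of the $a_i$ over $j$ and its descendants. Let $E_n$ be the sum of the matrices $\sqrt{t_j}\,e_{j,p(j)}$ with $l(j)-l(p(j))=n$. The children of a vertex have different values of $l$, so $E_n$ has at most one non-zero entry in each row and column. Thus $\sum\Psi(E_n)=\lambda$ and $\sum n|E_n|^2=\sum l(j)a_j$.

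For the reverse inequality we may assume $a_r>0$, by continuity. Take a minimizer and $Y$ as in Lemma \ref{basic}(3), and let $V_y$ denote the eigenspaces of $Y$. On $V_y$ we have $\lambda\le\sum E_nE_n^*$. So $\lambda$ has at most $\sum_{n\ge1}\dim V_{y-n}$ positive eigenvalues there. But only one eigenvalue of $\lambda$ is not positive. Hence the spectrum of $Y$ lies in $y_0+\mathbb Z_{\ge0}$, where $V_{y_0}$ is the corresponding eigenline, and by induction $\dim(V_{y_0}+\dots+V_{y_0+l})\le2^l$. It follows that $\la\lambda,Y\ra=\sum l_ja_j$ with positive integers $l_j$, of which at most $2^l-1$ are $\le l$. Such a sum is at least $\sum l(j)a_j$.

Since $\kappa$ is even, this determines $\kappa$ completely for $r=2$.
\end{example}

\section{A comparison theorem for triple products}

In this section $G$ may again be real or complex. On $\fa^3$ we consider the $\W^3$-invariant measure
$$d\bfm(\Lambda)=\Big(\int_X\phi_{\lambda_1}\phi_{\lambda_2}\phi_{\lambda_3}\,dx\Big)\,d\sigma(\lambda_1)\,d\sigma(\lambda_2)\,d\sigma(\lambda_3)\ .$$
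The integral in brackets is bounded and continuous. It is non-negative, as one sees from Lemma \ref{w}(2) below. In rank one it is the kernel of the dual convolution structure of \cite{FJK}. We write $|\Lambda|=\sum|\lambda_i|$. We denote by $U_\delta(\lambda)$ the ball of radius $\delta$ in $\fa$ and set $U_\delta(\Lambda)=\prod U_\delta(\lambda_i)$.

To $h_1,h_2,h_3\in PW_R^\W$ with kernels $\mathsf k_i$ we attach the function
$$w(x_1,x_2)=\int_X\mathsf k_1(x_1,x)\,\mathsf k_2(x_2,x)\,\mathsf k_3(o,x)\,dx\ .$$
It is invariant under the diagonal action of $K$. It vanishes unless both $x_i$ lie in the ball $B_{2R}$ of radius $2R$ about $o$.

\begin{lemma}\label{w}
\begin{enumerate}
\item For joint eigenfunctions $f_i\in L^{p_i}(\Gamma\backslash X)$, $\sum1/p_i=1$, with parameters $\lambda_i$,
$$\int_{\Gamma\backslash G}\int_{X^2}w(x_1,x_2)f_1(gx_1)f_2(gx_2)f_3(go)\,dx_1dx_2\,dg=\bc(f_1,f_2,f_3)\prod_ih_i(\lambda_i)\ .$$
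\item $\|w\|_2^2=\int\prod_i|h_i(\lambda_i)|^2\,d\bfm(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) All integrals converge absolutely by H\"older's inequality. Integrating over $x_1,x_2$ with (\ref{kernel}) leaves $h_1(\lambda_1)h_2(\lambda_2)$ times the integral of $\mathsf k_3(y,x)f_1(x)f_2(x)f_3(y)$ over $\Gamma\backslash(X\times X)$. Now apply (\ref{kernel}) in $y$.

(2) Put $\mathsf K_i(x,x')=\int\mathsf k_i(y,x)\overline{\mathsf k_i(y,x')}\,dy$. Then $\|w\|_2^2$ is the integral of the $G$-invariant function
$$\mathsf K_1(x,x')\,\mathsf K_2(x,x')\,\mathsf k_3(y,x)\overline{\mathsf k_3(y,x')}$$
over $x,x'$, with $y=o$. As $G$ is unimodular, we may instead fix $x'=o$ and integrate over $x,y$. The result is $\int_X\prod_i\mathsf K_i(x,o)\,dx$, and (\ref{planch}) applies.
\end{proof}

\begin{theorem}\label{above}
For every $b>0$ there are $C,M>0$, depending only on $G$ and $b$, with the following property. If $\Gamma$ is discrete, $f_i\in L^{p_i}(\Gamma\backslash X)$, $\sum1/p_i=1$, are joint eigenfunctions of norm one with parameters $\Lambda$, and $T=2+|\Lambda|$, then
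$$|\bc(f_1,f_2,f_3)|^2\le CT^M\Big(\int e^{-b|\Lambda'-\re\Lambda|}\,d\bfm(\Lambda')+e^{-bT}\Big)\ .$$
\end{theorem}

\begin{proof}
We need multipliers which decay exponentially over a range of length $T$ and have exponential type only $O(\log T)$. We use a product of the kind introduced by Ingham \cite{In}. With $Q=\lceil bT\rceil$ set
$$h_0(\xi)=\chi(\xi)\prod_{l=1}^r\prod_{n=1}^Q\sinc(b\xi_l/n)\ .$$
Its type is $O(\sum_{n\le Q}1/n)=O(\log T)$. Stirling's formula gives
$$\prod_{n\le Q}\min(1,n/x)\le C\sqrt Q\,e^{-\min(x,Q)}\qquad(x>0).$$
Hence (\ref{sinc}) yields
\begin{equation}\label{h0}
|h_0(\xi)|\le CT^M(1+|\xi|)^{-d}e^{-b\min(|\re\xi|,T)}\qquad(|\im\xi|\le|\rho|)\ .
\end{equation}
Now put
$$h_i(\xi)=1-\prod_{s\in\W}\big(1-h_0(s\xi-\lambda_i)\big)\ .$$
Then $h_i\in PW_R^\W$ with $R=O(\log T)$, and $h_i(\lambda_i)=1$. For real $\xi$ we have $|h_i(\xi)|\le CT^M\sum_s|h_0(s\xi-\lambda_i)|$. By Lemma \ref{w}(1) and the inequalities of H\"older and Cauchy--Schwarz,
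$$|\bc(f_1,f_2,f_3)|\le\|w\|_1\le\vol(B_{2R})\|w\|_2\le CT^M\|w\|_2\ .$$
Lemma \ref{w}(2), the bound (\ref{h0}) and the invariance of $\bfm$ finish the proof.
\end{proof}

\begin{theorem}\label{below}
Let $\Gamma$ be a torsion-free cocompact lattice, $\Lambda\in\fa^3$, $0<3\delta<\min|\lambda_i|$ and $b>0$. If $\tau$ is large and $\bfm(\tau U_\delta(\Lambda))\ge e^{-b\tau}$, then there are $L^2$-normalized joint eigenfunctions on $\Gamma\backslash X$, with real parts of their parameters in $\tau U_{2\delta}(\Lambda)$, such that
$$|\bc(f_1,f_2,f_3)|^2\ge\tau^{-M}\,\bfm(\tau U_\delta(\Lambda))\ .$$
Here $M$ does not depend on $\tau$.
\end{theorem}

\begin{proof}
We let $\tau\to\infty$ through values which satisfy the hypothesis. This time we use multipliers of bounded type. With $n=\lceil\tau\rceil$ and a constant $R_0$ set
$$P_\tau(\xi)=c_\tau\,\chi(\xi/\tau)\prod_{l=1}^r\sinc^{2n}(R_0\xi_l/n)\ ,$$
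where $c_\tau$ is chosen so that $\int_\fa P_\tau=1$. The numbers $c_\tau$ are bounded. Let $\tilde h_i$ be the sum of the $\W$-translates of $P_\tau*{\bf 1}_{\tau U_{3\delta/2}(\lambda_i)}$. Then $\tilde h_i\in PW_R^\W$ with $R$ independent of $\tau$.

If $|\re\xi|\ge\delta\tau/2$ and $|\im\xi|\le|\rho|$, then by (\ref{sinc}) the product in $P_\tau$ is at most $C(4\sqrt r/R_0\delta)^{2n}$. Thus we can fix $R_0$ so large that the following holds for large $\tau$:
\begin{enumerate}
\item[(a)] $\tilde h_i\ge\frac12$ on $\tau U_\delta(\lambda_i)$.
\item[(b)] For $|\im\xi|\le|\rho|$ one has $|\tilde h_i(\xi)|\le C\tau^r(1+|\xi|/\tau)^{-d-2}$. If $\re\xi\notin\tau\W U_{2\delta}(\lambda_i)$, this holds with an additional factor $e^{-b\tau}$.
\end{enumerate}
Put $h_i(\xi)=\tau^{-2}(\la\xi,\xi\ra+|\rho|^2)\tilde h_i(\xi)$, and let $w$ be attached to $h_1,h_2,h_3$. By (a),
\begin{equation}\label{wlarge}
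\|w\|_2^2\ge C^{-1}\bfm(\tau U_\delta(\Lambda))\ge C^{-1}e^{-b\tau}\ .
\end{equation}

Let $\varpi$ be the representation of $G\times G$ on $L^2(X\times X)$. Let $G_1=G\times\{1\}$ and $G_2=\{1\}\times G$, and let $G_3$ be the diagonal. Denote their Casimir operators by $\Delta_i$. If $w_i$ is obtained from $w$ by changing $h_i$ to $\tilde h_i$, then $w=-\tau^{-2}\Delta_iw_i$. For $i=3$ this uses the invariance of the kernels and an integration by parts in $x$. Lemma \ref{w}(2), together with (b) and (\ref{wlarge}), gives $\|w_i\|_2\le C\|w\|_2$. So the unit vectors $v_\tau=w/\|w\|_2$ satisfy
\begin{equation}\label{escape}
\|\varpi(F)v_\tau\|_2\le C\tau^{-2}\|\Delta_iF\|_1\longrightarrow0\qquad(F\in C_c^\infty(G_i),\ i=1,2,3)\ .
\end{equation}

The sum $\sum_{\gamma_1,\gamma_2\in\Gamma}w(g^{-1}\gamma_1x_1,g^{-1}\gamma_2x_2)$ is a function of $(x_1,x_2,go)\in(\Gamma\backslash X)^3$. We compute its norm in two ways: by Parseval's identity and Lemma \ref{w}(1), and by unfolding. For an orthonormal basis of joint eigenfunctions $f$ with parameters $\lambda_f$, and a relatively compact fundamental domain $\mathcal F\subseteq G$, we obtain
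\begin{multline*}
\sum_{f_1,f_2,f_3}|\bc(f_1,f_2,f_3)|^2\prod_i|h_i(\lambda_{f_i})|^2\\
=\sum_{\gamma_1,\gamma_2\in\Gamma}\int_{\mathcal F}\big(\varpi(g^{-1}\gamma_1g,g^{-1}\gamma_2g)w,w\big)\,dg\ .
\end{multline*}
As $R$ is fixed, only a fixed finite set of pairs contributes. By (\ref{escape}) and Lemma \ref{offdiag} below, each pair other than $(1,1)$ contributes $o(\|w\|_2^2)$. Hence the left side equals
\begin{equation}\label{weyl}
\big(\vol(\Gamma\backslash X)+o(1)\big)\|w\|_2^2\ .
\end{equation}
By (b), the triples with some $\re\lambda_{f_i}\notin\tau\W U_{2\delta}(\lambda_i)$ contribute $O(\tau^Me^{-2b\tau})$. This is negligible by (\ref{wlarge}). There are $O(\tau^{3d})$ other triples, each with weight $O(\tau^{6r})$, and the theorem follows.
\end{proof}

\begin{lemma}\label{offdiag}
Let $\gamma_1,\gamma_2\in G$ be not both central, and let $\nu$ be the image of normalized Haar measure on $\mathcal F$ under $\iota(g)=(g^{-1}\gamma_1g,g^{-1}\gamma_2g)$. If unit vectors $v_\tau$ satisfy (\ref{escape}), then $\varpi(\nu)v_\tau\to0$.
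\end{lemma}

\begin{proof}
Let $S$ be the group generated by the elements $\iota(g)^{-1}\iota(g')$ with $g,g'\in G$. It is arcwise connected, hence an analytic subgroup. It is non-trivial and normalized by $G_3$. Since $\fg$ is simple, the Lie algebra of $S$ is a factor of $\fg\oplus\fg$, or all of $\fg\oplus\fg$, or the graph of an automorphism commuting with $\Ad(G)$. Such an automorphism is the identity. So $S$ is one of $G_1$, $G_2$, $G_3$, $G\times G$. In each case (\ref{escape}) and approximation give $\varpi(F)v_\tau\to0$ for all $F\in L^1(S)$.

By Baire's theorem there is an $n$ for which the image of the analytic map
$$G^{2n}\to S,\qquad(g_1,\dots,g_{2n})\mapsto\iota(g_1)^{-1}\iota(g_2)\cdots\iota(g_{2n-1})^{-1}\iota(g_{2n})$$
has interior points. By Sard's theorem and analyticity, this map is a submersion outside a null set. Therefore $(\varpi(\nu)^*\varpi(\nu))^n=\varpi(F)$ with $F\in L^1(S)$. The spectral theorem gives $\|\varpi(\nu)v_\tau\|^{2n}\le(\varpi(F)v_\tau,v_\tau)\to0$.
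\end{proof}

\begin{corollary}\label{indep}
Let $\Gamma$ be a torsion-free cocompact lattice, and let all entries of $\Lambda\in\fa^3$ be non-zero. Let $\bc_{\delta,\tau}$ be the largest value of $|\bc(f_1,f_2,f_3)|$ over $L^2$-normalized joint eigenfunctions with real parts of their parameters in $\tau U_\delta(\Lambda)$. Then
$$\lim_{\delta\to0}\limsup_{\tau\to\infty}\frac{\log\bc_{\delta,\tau}}{\tau}
=\lim_{\delta\to0}\limsup_{\tau\to\infty}\frac{\log\bfm(\tau U_\delta(\Lambda))}{2\tau}\ .$$
In particular, the left side does not depend on $\Gamma$.
\end{corollary}

\begin{proof}
For small $\delta$, Theorem \ref{above} and the polynomial bound for sup norms show that $\bc_{\delta,\tau}^2\le C\tau^M(\bfm(\tau U_{2\delta}(\Lambda))+e^{-b\tau})$, where $b$ is as large as we please. The other inequality is Theorem \ref{below}.
\end{proof}

\begin{remark}
Formula (\ref{weyl}) is a Weyl law for triple products, and discarding the non-trivial pairs is the familiar step from \cite{DG}. Wyman \cite{Wy} proved a Weyl law of this kind on general manifolds, for frequencies which satisfy the triangle inequalities. The point of (\ref{weyl}) is that the relative error is $o(1)$ even when the main term is exponentially small.
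\end{remark}

\section{Applications to complex groups}

Now let $G$ be complex, so that all roots have multiplicity two. Let $J$ be the $K$-invariant function on $\fp$ with $J(Z)=\prod_{\alpha>0}\alpha(Z)/\sinh\alpha(Z)$ for $Z\in\fa$. Then (cf.\ \cite[Ch.\ IV]{He})
$$\phi_\lambda(\exp(Z)o)=J(Z)\int_Ke^{i\la\Ad(k)\lambda,Z\ra}\,dk\ .$$
Up to constants, $dx=J(Z)^{-2}dZ$, and $\sigma$ is the radial part of Lebesgue measure on $\fp$. So exactly one factor $J$ survives in the definition of $\bfm$. Let
$$q(\xi)=(2\pi)^{-d}\int_\fp J(Z)e^{i\la\xi,Z\ra}\,dZ\ .$$
For bounded integrable $K^3$-invariant functions $F$ on $\fp^3$ we obtain, with a constant $c_0>0$,
\begin{equation}\label{flat}
\int_{\fa^3}F\,d\bfm=c_0\int_{\fp^3}F(\eta_1,\eta_2,\eta_3)\,q(\eta_1+\eta_2+\eta_3)\,d\eta\ .
\end{equation}
The properties of $q$ which we need are collected in Lemma \ref{levy} at the end of this section.

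\begin{theorem}\label{upper}
There are $C,M>0$, depending only on $G$, with the following property. If $\Gamma$ is discrete and $f_i\in L^{p_i}(\Gamma\backslash X)$, $\sum 1/p_i=1$, are joint eigenfunctions with parameters $\Lambda$, then
$$|\bc(f_1,f_2,f_3)|\le C(1+|\Lambda|)^M e^{-I(\re\Lambda)}\prod_i\|f_i\|_{p_i}\ .$$
\end{theorem}

\begin{proof}
Apply Theorem \ref{above} with $b=2L+1$, and write $I=I(\re\Lambda)$. Since $I\le LT$, we have $e^{-bT}\le e^{-2I}$. Put
$$D(\eta)=\sum_i\operatorname{dist}\big(\eta_i,\Ad(K)\re\lambda_i\big),\qquad\xi=\eta_1+\eta_2+\eta_3\ .$$
Then $\kappa(\xi)\ge I-LD$. With $\epsilon=1/T$ it follows that
$$e^{-bD}\le e^{-D}e^{2(1-\epsilon)(\kappa(\xi)-I)}\le Ce^{-2I}e^{-D}e^{2(1-\epsilon)\kappa(\xi)}\ .$$
For fixed $\xi$ the integral of $e^{-D}$ over $\eta_1,\eta_2$ is $O(T^{2d})$. Thus (\ref{flat}) and Lemma \ref{levy}(1) give
$$\int e^{-b|\Lambda'-\re\Lambda|}\,d\bfm(\Lambda')\le\int e^{-bD}\,d\bfm\le CT^Me^{-2I}\ ,$$
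as required.
\end{proof}

\begin{theorem}\label{sharp}
Let $\Gamma$ be a torsion-free cocompact lattice. For every $\Lambda\in\fa^3$ there are, as $\tau\to\infty$, $L^2$-normalized joint eigenfunctions on $\Gamma\backslash X$ with parameters $\tau\Lambda+o(\tau)$ such that
$$|\bc(f_1,f_2,f_3)|=e^{-\tau I(\Lambda)+o(\tau)}\ .$$
\end{theorem}

\begin{proof}
The function $I$ is homogeneous and Lipschitz. So the upper bound follows from Theorem \ref{upper} and the polynomial bound for sup norms.

For the lower bound assume first that all $\lambda_i\ne0$. Choose $\xi_i\in\Ad(K)\lambda_i$ such that $\xi=\sum\xi_i$ has $\kappa(\xi)=I(\Lambda)$. Suppose that $\eta_1$, $\eta_2$ and $\sum\eta_i$ are within $\delta\tau/3$ of $\tau\xi_1$, $\tau\xi_2$ and $\tau\xi$. Then each $\eta_i$ is $K$-conjugate to a point of $\tau U_\delta(\lambda_i)$. By (\ref{flat}) and Lemma \ref{levy}(2),
$$\bfm(\tau U_\delta(\Lambda))\ge e^{-2\tau I(\Lambda)-C\sqrt\tau}$$
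for all large $\tau$, and Theorem \ref{below} applies.

For general $\Lambda$ choose $\Lambda^{(j)}\to\Lambda$ with non-zero entries, and admissible radii $\delta_j\to0$. Apply the above to $\Lambda^{(j)}$ and $\delta_j$, and let $j$ tend to infinity sufficiently slowly with $\tau$.
\end{proof}

\begin{lemma}\label{levy}
The function $q$ is a probability density, and the following hold:
\begin{enumerate}
\item $\int_\fp e^{2(1-\epsilon)\kappa(\xi)}q(\xi)\,d\xi\le C\epsilon^{-M}$ for $0<\epsilon<1$.
\item For $\xi\in\fp$, $\delta>0$ and large $\tau$, one has $\int_{|\eta-\tau\xi|<\delta\tau}q(\eta)\,d\eta\ge e^{-2\tau\kappa(\xi)-C\sqrt\tau}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use L\'evy's series for the stochastic area (cf.\ \cite{Le,Ga}). Let $\mathsf E_1,\mathsf E_2,\dots$ be independent Gaussian vectors in $\fg$ with density proportional to $e^{-|E|^2}$. For $Z\in\fa$ the non-zero eigenvalues of $\ad Z$ are the numbers $\pm\alpha(Z)$, each root counted twice. By (\ref{moment}),
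$$\mathbb E\,e^{i\la\Psi(\mathsf E_n),Z\ra}=\prod_{\alpha>0}\big(1+\alpha(Z)^2\big)^{-1}\ .$$
The vectors $\Psi(\mathsf E_n)$ have mean zero, so the series
$$\mathcal A=\sum_{n\ge1}\frac{\Psi(\mathsf E_n)}{\pi n}$$
converges in $L^2$. By the product formula for $\sinh$, its characteristic function is $J$. Hence $q$ is the density of $\mathcal A$. Write $\mathcal A=\mathcal A'+\mathcal A''$, where $\mathcal A'$ is the sum of the first $n_0$ terms.

(1) The characteristic function of $\mathcal A''$ is holomorphic on a ball whose radius tends to infinity with $n_0$. So we can fix $n_0$ with $\mathbb E\,e^{2L|\mathcal A''|}<\infty$. Taking $E_n=\mathsf E_n/\sqrt{\pi n}$ in (\ref{kappa}) shows that
$$2\kappa(\mathcal A)\le\sum_{n\le n_0}|\mathsf E_n|^2+2L|\mathcal A''|\ .$$
Assertion (1) follows by independence, with $M=\frac12n_0\dim\fg$.

(2) Take $n_0=d$ and a minimizer $(E_n)_{n\le d}$ for $\xi$. Consider the event that $|\mathsf E_n-\sqrt{\pi n\tau}\,E_n|\le1$ for $n\le d$ and that $|\mathcal A''|$ is at most a large constant. Its probability is at least $e^{-2\tau\kappa(\xi)-C\sqrt\tau}$, and on it $\mathcal A=\tau\xi+O(\sqrt\tau)$.
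\end{proof}

\begin{conjecture}
Theorems \ref{upper} and \ref{sharp} hold for every real simple group.
\end{conjecture}

\begin{remark}
(a) By Section 4, the conjecture reduces to estimates for $\bfm$, in which no lattice appears.

\noindent(b) Here is some evidence for $SL(3,\R)$. Pair a fixed cusp form and a fixed degenerate Eisenstein series with a normalized cusp form of parameter $(t_1,t_2,t_3)=(a_1,a_2,-a_1-a_2)$, where $a_1\ge a_2\ge0$. By \cite{St} and Stirling's formula, the archimedean factor of this Rankin--Selberg integral decays with exponent
$$\frac\pi4\Big(3\sum_j|t_j|-\sum_{i<j}|t_i-t_j|\Big)=\frac\pi2(a_1+2a_2)\ .$$
This is the value of $\kappa$ found in Example \ref{SLn}.
\end{remark}

\section{An estimate beyond the crown for real groups}

We return to an arbitrary real simple group. We will show that the exponent $\kappa_\Omega$ can be attained only in the directions of $\mathcal S$. The reason is that $f_1$ and $f_2$ are not merely holomorphic on $\Xi$. They also satisfy a differential equation, which restricts their singularities at a corner of $\Xi$.

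\begin{theorem}\label{real}
Let $\Gamma$ be discrete, and let $f_1\in L^\infty$, $f_2\in L^2$ be joint eigenfunctions on $\Gamma\backslash X$. Let $\mathcal C\subseteq\fa$ be a closed cone with $\mathcal C\cap\mathcal S=\{0\}$. Then there are $C,\epsilon>0$ such that
$$|\bc(f_1,f_2,f)|\le Ce^{-\kappa_\Omega(\re\lambda)-\epsilon|\lambda|}\|f\|_2$$
for all joint eigenfunctions $f\in L^2(\Gamma\backslash X)$ whose parameter satisfies $\re\lambda\in\mathcal C$.
\end{theorem}

\begin{proof}
Suppose not. Then there are joint eigenfunctions $F_n$ of norm one, with parameters $\lambda_n$, such that $\tau_n=|\lambda_n|\to\infty$, $\lambda_n/\tau_n\to\lambda\in\mathcal C$, and the numbers $c_n=\bc(f_1,f_2,F_n)$ satisfy
\begin{equation}\label{assume}
\liminf\tau_n^{-1}\log|c_n|\ge-\kappa_\Omega(\lambda)\ .
\end{equation}
We will show that the unit vector $\lambda$ lies in $\mathcal S$. Choose an extreme point $Y_0$ with $\kappa_\Omega(\lambda)=\la\lambda,Y_0\ra$, and use the notation at the end of Section 2.

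\smallskip{\it Step 1.} The functions
$$\Phi_n(x_1,x_2)=\int_{\Gamma\backslash G}f_1(gx_1)f_2(gx_2)F_n(go)\,dg$$
are uniformly bounded on $X\times X$. In each variable they are Laplace eigenfunctions with a fixed eigenvalue. By \cite{KSch}, every Laplace eigenfunction on $X\times X$ extends holomorphically to $\Xi\times\Xi$. By the closed graph theorem the extensions of the $\Phi_n$ are locally uniformly bounded. So the upper semicontinuous function
$$u(z)=\limsup_{n\to\infty,\ z'\to z}\tau_n^{-1}\log|\Phi_n(z')|$$
satisfies $u\le0$ on $\Xi\times\Xi$.

On the diagonal we have $\Phi_n(z,z)=c_n\phi_{-\lambda_n}(z)$. As $\phi_{-\lambda_n}$ is positive definite, there are probability measures $\nu_n$ on $\fa$ with
$$\phi_{-\lambda_n}(\exp(Z)o)=\int_\fa e^{-i\tau_n\la\eta,Z\ra}\,d\nu_n(\eta)\qquad(Z\in\fa+i\Omega)\ .$$
For real $Z$, the defining integral shows that $\phi_{-\lambda_n}(\exp(Z/\tau_n)o)$ converges to $\int_Ke^{-i\la\Ad(k)\lambda,Z\ra}dk$. Hence $\nu_n$ converges weakly to the projection to $\fa$ of the invariant measure on $\Ad(K)\lambda$. The support of this limit contains $\lambda$. It follows that $\phi_{-\lambda_n}(\exp(iY)o)\ge e^{\tau_n(\la\lambda,Y\ra-o(1))}$ for $Y\in\Omega$. With (\ref{assume}) we get
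\begin{equation}\label{contact}
u(z_s,z_s)\ge-s\kappa_\Omega(\lambda),\qquad z_s=\exp(-isY_0)z_0,\quad0<s<1\ .
\end{equation}

\smallskip{\it Step 2.} Let $\fh^\perp$ be the orthogonal complement of $\fh$ in $\fg$. The map
$$\fh^\perp\times\fq\to G_\C/K_\C,\qquad(x,y)\mapsto\exp(x)\exp(-iy)z_0$$
is a chart at $z_0$. Indeed, the dimensions agree. A covector $\re\la\mu,\cdot\ra$ with $\mu\in e^{i\ad Y_0}\fp_\C$ which kills $\fg$ has $\mu\in i\fq$, and it vanishes if it also kills $i\fq$.

If $y=\Ad(h)Y\in\mathcal V$ is small, then so is $Y\in\fa$, because $\ad Y$ and $\ad y$ have the same spectrum. Then $Y_0-Y\in\Omega$, and
$$\exp(-iy)z_0=h\exp(i(Y_0-Y))o\in\Xi\ .$$

Let $\mathcal V^*=\{\xi\in\fq:\la\xi,\mathcal V\ra\ge0\}$, and let $\beta(y)=\log\int_{\mathcal V^*}e^{-\la\xi,y\ra}d\xi$ for $y\in\mathcal V$. By Lemma \ref{causal}(1) the function $\beta$ is smooth, is bounded below on bounded sets, and tends to infinity at $\partial\mathcal V$. Moreover $-d\beta(y)\in\mathcal V^*$, and $\beta(sY_0)=O(|\log s|)$ as $s\to0$.

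For small $s>0$ we maximize $u-\varphi_s$, where
$$\varphi_s=\sum_{i=1,2}\big(|x_i|^2+|y_i|^2+s\beta(y_i)\big),$$
over the part of a fixed small closed coordinate ball on which $y_1,y_2\in\mathcal V$. The maximum is attained, and by (\ref{contact}) it is at least $-O(s|\log s|)$. Since $u\le0$, the maximizers tend to the origin. They are therefore local maxima.

Let $\mu_1,\mu_2\in\fg_\C$ represent $d\varphi_s$ at a maximizer, as in Lemma \ref{touch} below, and put $\xi_i=-s\,d\beta(y_i)\in\mathcal V^*$. As $s\to0$,
$$\mu_i=-i\xi_i+o(1+|\xi_i|)\ .$$
By Lemma \ref{touch}, $\mu_1+\mu_2$ lies in $\fp_\C$ and has square $-1$ with respect to $\la\cdot,\cdot\ra$. Hence
$$|\xi_1+\xi_2|^2=1+o(1+|\xi_1|^2+|\xi_2|^2)\ .$$
The closed convex cone $\mathcal V^*$ contains no line, so $|\xi_1|+|\xi_2|\le C|\xi_1+\xi_2|$. Thus the $\xi_i$ stay bounded. Elements of $\fp$ with the same $G_\C$-invariants are $K$-conjugate. Passing to a limit in Lemma \ref{touch}, we therefore obtain $\xi_1,\xi_2\in\mathcal V^*$ with
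\begin{equation}\label{null}
\la\xi_1,\xi_1\ra=\la\xi_2,\xi_2\ra=0,\qquad\xi_1+\xi_2\in\Ad(K)\lambda\ .
\end{equation}

\smallskip{\it Step 3.} As $\xi_1+\xi_2\in\fp$, we can write
$$\xi_1=Z_1+(E+\theta E),\qquad\xi_2=Z_2-(E+\theta E)$$
with $Z_i\in\fg_0\cap\fp$ and $E\in\fg_1$. By Lemma \ref{causal}(2) we may assume that $E=\sum t_jE_j$ with $t_j\ge0$, where $(H_j,E_j,-\theta E_j)$ are commuting $\mathfrak{sl}_2$-triples for orthogonal roots $\gamma_j\in\Sigma_1$. The element $Y_0-\frac\pi4H_j$ commutes with the $j$-th triple. Hence, for $t\in\R$,
$$e^{t\ad(E_j-\theta E_j)}Y_0=Y_0+\tfrac\pi4\big((\cosh2t-1)H_j-\sinh2t\,(E_j+\theta E_j)\big)\ .$$
These elements lie in $\mathcal V$. Letting $t\to\pm\infty$ shows that $H_j\pm(E_j+\theta E_j)\in\overline{\mathcal V}$.

Write $Z_i=\sum_jp_{ij}H_j+Z_i'$ with $Z_i'$ orthogonal to all $H_j$. We have $\la E_j+\theta E_j,E_j+\theta E_j\ra=-|H_j|^2$, so $\xi_i\in\mathcal V^*$ implies $p_{ij}\ge t_j$. On the other hand, (\ref{null}) says that
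$$0=\sum_j(p_{ij}^2-t_j^2)|H_j|^2+|Z_i'|^2\ .$$
Therefore $Z_1=Z_2=\sum t_jH_j$. So $\lambda$ is $\W$-conjugate to $2\sum t_jH_j\in\mathcal S$, a contradiction.
\end{proof}

It remains to prove the lemma which was used in Step 2.

\begin{lemma}\label{touch}
Let $\varphi$ be a smooth real function such that $u-\varphi$ has a finite local maximum at $z=(z_1,z_2)\in\Xi\times\Xi$. Define $\mu_1,\mu_2\in\fg_\C$ by
$$\frac d{dt}\Big|_{t=0}\varphi\big(\exp(tV_1)z_1,\exp(tV_2)z_2\big)=\re\big(\la\mu_1,V_1\ra+\la\mu_2,V_2\ra\big)\qquad(V_i\in\fg_\C)\ .$$
Then $\la\mu_i,\mu_i\ra=0$ and $\mu_1+\mu_2\in\fp_\C$. Moreover $p(\mu_1+\mu_2)=p(-i\lambda)$ for every invariant polynomial $p$ on $\fg_\C$.
\end{lemma}

\begin{proof}
We work in holomorphic coordinates. After adding $|\cdot-z|^2$ to $\varphi$, the maximum is strict. Along a subsequence, $|\Phi_n|e^{-\tau_n\varphi}$ then attains its maximum over a fixed small ball at points $z^{(n)}\to z$. Let $\ell$ be the complex linear form with $\re\ell=d\varphi(z)$. The holomorphic functions
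$$\zeta\mapsto\Phi_n(z^{(n)}+\zeta/\tau_n)/\Phi_n(z^{(n)})$$
equal one at the origin and are bounded by $e^{\re\ell(\zeta)+o(1)}$, locally uniformly in $\zeta$. By the theorems of Montel and Liouville they converge to $e^{\ell(\zeta)}$. So for a holomorphic differential operator $D$ of order $m$, the quotient
$$\tau_n^{-m}D\Phi_n(z^{(n)})/\Phi_n(z^{(n)})$$
tends to the value of the principal symbol of $D$ at $(z,\ell)$.

Taking for $D$ the two Laplacians gives $\la\mu_i,\mu_i\ra=0$. The diagonal action of $\fk$ annihilates $\Phi_n$, which gives $\mu_1+\mu_2\perp\fk$. Finally, let $p$ be homogeneous of degree $m$, and let $D$ be a central element of $U(\fg_\C)$ with symbol $p$, acting diagonally. We have
$$\Phi_n(hx_1,hx_2)=\int_{\Gamma\backslash G}f_1(gx_1)f_2(gx_2)F_n(gh^{-1}o)\,dg\qquad(h\in G)\ .$$
So $D$ acts on $\Phi_n$ by the same scalar as on $\phi_{-\lambda_n}$, and this scalar equals $\tau_n^m(p(-i\lambda)+o(1))$.
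\end{proof}

\end{document}
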